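\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\aut}{\mathfrak{aut}^{X}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
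\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\begin{document}
\title{Uniqueness of singular shrinking gradient K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a shrinking gradient K\"ahler-Ricci soliton on a polarised Fano fibration with klt singularities is determined, up to biholomorphism, by the underlying complex space. A boundary divisor is allowed, and neither the soliton vector field nor the algebraic structure is fixed in advance. This proves the uniqueness part of a conjecture of Sun-Zhang.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A \emph{shrinking gradient K\"ahler-Ricci soliton} on a complex manifold is a K\"ahler form $\omega$, together with a smooth real-valued function $f$, such that $X=\nabla f$ is real holomorphic and
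\begin{equation}\label{krs}
\rho_{\omega}+i\partial\bar\partial f=\omega,
\end{equation}
where $\rho_\omega$ is the Ricci form. One calls $X$ the \emph{soliton vector field} and $f$ the \emph{soliton potential}. We always fix the additive constant in $f$ by
\begin{equation}\label{normal}
\Delta_{\omega}f-\tfrac12X\cdot f+f=0.
\end{equation}

These solitons model finite-time singularities of the K\"ahler-Ricci flow, and the models that occur are in general singular themselves. Sun-Zhang \cite{SZ} introduced an algebraic framework that accommodates both the smooth and the singular ones. We state it with a boundary divisor.

\begin{definition}\label{pff}
A \emph{polarised log Fano fibration} $(M,\,D,\,\xi)$ consists of the following.
\begin{itemize}
\item A klt pair $(M,\,D)$, where $D$ is an effective $\mathbb{Q}$-divisor.
\item A projective surjective morphism $\pi:M\to B$ onto a normal affine variety such that $\pi_*\mathcal{O}_M=\mathcal{O}_B$ and $-(K_M+D)$ is $\pi$-ample.
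\item A vector field $\xi$ in the Lie algebra of a real torus acting algebraically on $(M,\,D)$ such that every non-constant eigenfunction $h\in\C[B]$ satisfies $\xi\cdot h=iah$ with $a>0$.
\end{itemize}
We write $M^{\circ}:=M^{\reg}\setminus\operatorname{Supp}D$ and $X:=-J\xi$.
\end{definition}

A nowhere vanishing local section $\sigma$ of $-m(K_M+D)$ defines a local volume form $|\sigma|^{-2/m}$ on $M^\circ$. Any volume form on $M^\circ$ can be written locally as $e^{-\phi_\sigma}|\sigma|^{-2/m}$, and we call the functions $\phi_\sigma$ its \emph{weights}.

\begin{definition}\label{shrinker}
A \emph{shrinker} on $(M,\,D,\,\xi)$ is a smooth solution $(\omega,\,f)$ of \eqref{krs} on $M^\circ$ with $\nabla f=X$ such that
\begin{enumerate}[label=(\alph*)]
\item the weights of $e^{-f}\omega^n$ are locally bounded on $M$, and
\item $f(x)\to+\infty$ as $x$ leaves every compact subset of $M$.
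\end{enumerate}
\end{definition}

When $D=0$, condition (a) says that $\omega$ has locally bounded potentials. Thus the singular K\"ahler-Ricci shrinkers of Sun-Zhang (see \cite[Definition 2.7]{XZ}) are shrinkers in this sense. So are all complete smooth solitons, by \cite[Theorem 3.1]{SZ} and \cite{CZ}, and so are the singular solitons that arise as non-collapsed limits of K\"ahler-Ricci flows, by Hallgren-Zhang \cite{HZ}. Sun-Zhang conjectured that a polarised Fano fibration admits a shrinker, unique up to automorphisms preserving $\xi$, if and only if it is K-polystable \cite[Conjecture 1.2]{SZ}. This article concerns the uniqueness assertion.

\subsection{Main results}
Our main theorem proves that assertion without fixing $\xi$.

\begin{mtheorem}[Uniqueness of shrinkers]\label{main}
Let $M$ be a normal complex space and let $D$ be a $\mathbb{Q}$-divisor on $M$. For $i=0,\,1$, suppose that $(M,\,D,\,\xi_i)$ is a polarised log Fano fibration for some algebraic structure on $M$, and that it carries a shrinker $\omega_i$. Then there is a biholomorphism $F$ of $M$ preserving $D$ such that
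$$F^*\omega_1=\omega_0\qquad\textrm{and}\qquad F_*\xi_0=\xi_1.$$
If $\xi_0=\xi_1$, then $F$ can be chosen in the identity component of the group of biholomorphisms preserving $D$ and $\xi_0$.
\end{mtheorem}

In particular, the singular limits studied in \cite{HZ} are determined by their underlying complex spaces.

For compact $M$, uniqueness is due to Tian-Zhu \cite{TZ1,TZ2} in the smooth case; for singular $M$, see \cite{BBEGZ,BWN}. For complete non-compact manifolds, uniqueness of the soliton vector field was proved under additional hypotheses in \cite{CDS,Cif,Esp}, and in general by Conlon-Deruelle \cite{CD}. Uniqueness of the metric was proved for toric solitons by Cifarelli \cite{Cif} and for asymptotically conical solitons by Esparza \cite{Esp}; see also \cite{CD0,LZ}. The closest result to ours is that of Esparza-Zhang \cite[Theorem 1.2]{EZ}, which is Theorem \ref{main} for complete metrics on smooth $M$ with $D=0$. Their proof rests on the non-negativity of the scalar curvature and on maximum principle estimates along the associated Ricci flow. Ours uses no curvature estimate, and it gives a different proof in the smooth case as well.

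Conditions (a) and (b) can be replaced by a single numerical condition. Let $\W(\xi)$ denote the weighted volume of $(M,\,D,\,\xi)$, defined in Section \ref{wvol} without reference to a soliton.

\begin{mtheorem}[Shrinkers are the solitons of maximal weighted volume]\label{volthm}
Let $(M,\,D,\,\xi)$ be a polarised log Fano fibration and let $(\omega,\,f)$ be any smooth solution of \eqref{krs} and \eqref{normal} on $M^\circ$ with $\nabla f=X$. If $D\neq0$, assume that the weights of $e^{-f}\omega^n$ are locally bounded above on $M$. Then
$$\int_{M^\circ}e^{-f}\omega^n\leq\W(\xi),$$
with equality if and only if $(\omega,\,f)$ is a shrinker.
\end{mtheorem}

Uniqueness fails without some such condition. The blowup of $\C^2$ at the origin carries the complete soliton of \cite{FIK}, and it also carries the restriction of the Koiso-Cao soliton \cite{Koi} on the blowup of $\mathbb{P}^2$. The latter satisfies (a) but not (b).

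We also obtain the following, the Lie algebra version of which is proved for smooth complete solitons in \cite{CD,EZ}.

\begin{mcorollary}[Reductivity]\label{reductive}
If $(M,\,D,\,\xi)$ carries a shrinker, then the group of biholomorphisms preserving $D$ and $\xi$ is the complexification of its compact subgroup of isometries. In particular, it is reductive.
\end{mcorollary}

We do not address existence or K-polystability, and smoothness on $M^\circ$ is part of our definition of a shrinker.

As in \cite{CDS,Esp,CD}, the vector field is determined by a Matsushima theorem, volume minimisation, and the conjugacy of maximal tori. As in \cite{Ber,Esp,EZ}, the metric is determined by Berndtsson's convexity theorem along a geodesic. Three ingredients let us carry this out on a singular non-compact space.
\begin{itemize}
\item We truncate metrics by a Legendre transform along the flow of $X$, in the spirit of \cite{RWN,BWN}. This reduces every statement about Monge-Amp\`ere masses to one on a compact manifold.
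\item We do not use the equality case of Berndtsson's theorem. Instead, we expand to second order at an endpoint of the geodesic, and find that the initial velocity is extremal for the Poincar\'e inequality (Proposition \ref{key}). This is reminiscent of the derivation of the Brascamp-Lieb inequality in \cite{BL}. Varying the weight in the Poincar\'e inequality then produces a holomorphic vector field (Lemma \ref{poincare}).
\item We deduce the Matsushima theorem from Proposition \ref{key}. In this way, we never integrate by parts across the singular set or at infinity.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item $n$ is the complex dimension of $M$ and $J$ is its complex structure.
\item $\Phi_s$ is the flow of $\frac12X$.
\item $G$ is the group of biholomorphisms of $M$ preserving $D$ and $\xi$, and $G_0$ is its identity component.
\item $\aut$ is the Lie algebra of real holomorphic vector fields on $M^{\reg}$ that commute with $X$ and are tangent to $D$.
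\item Integrals are taken over $M^\circ$ unless otherwise stated, and ``psh'' means plurisubharmonic.
\end{itemize}

\section{Preliminaries}

In this section, we fix a polarised log Fano fibration $(M,\,D,\,\xi)$ and collect the algebraic and analytic facts that we need.

\subsection{The automorphism group of a polarised log Fano fibration}\label{alg}
Choose $m$ such that $L:=-m(K_M+D)$ is a line bundle and the ring $A=\bigoplus_{l\geq0}A_l$ of algebraic sections of the powers of $L$ is generated by $A_1$ over $A_0=\C[B]$. Then $M=\Proj A$. Choose non-constant $\xi$-eigenvectors $z_1,\ldots,z_p$ generating the algebra $A_0$, and $\xi$-eigenvectors $\sigma_0,\ldots,\sigma_q$ generating the $A_0$-module $A_1$. These embed $M$ in $\C^p\times\mathbb{P}^q$, and $|z_j|^2\circ\Phi_s=e^{a_js}|z_j|^2$ with $a_j>0$. The sets $M_R:=\{|z|\leq R\}$, $R>0$, are therefore compact, and every backward orbit of $\Phi_s$ enters $M_R$ and stays there. Let $o\in B$ be the point $z=0$ and let $\mathfrak{m}$ be its ideal.

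The eigenspaces $A_{l,a}\subseteq A_l$ of $\xi$ are finite-dimensional, and the $\mathfrak{m}$-adic completion of $A_l$ is $\hat{A}_l=\prod_aA_{l,a}$. Since $\pi$ is projective, $\hat A_l$ is also the completion at $o$ of the analytic direct image of $L^l$. Holomorphic sections of $L^l$ thus inject into $\hat{A}_l$. It follows that holomorphic eigensections of $\xi$ are algebraic, and in particular that $\xi$-invariant holomorphic functions on $M$ are constant.

\begin{lemma}\label{group}
$G$ is a linear algebraic group acting algebraically on $M$, with Lie algebra $\aut$.
\end{lemma}

\begin{proof}
Let $\tilde G$ be the group of automorphisms of the algebra $A$ that preserve $D$ and every $A_{l,a}$. It is linear algebraic because $A$ is finitely generated. Elements of $G$ act canonically on holomorphic sections of $L^l$ and commute with $\xi$, so $G\subseteq\tilde G$. Conversely, an element of $\tilde G$ induces some $g\in G$, and it differs from the canonical action of $g$ by a $\xi$-invariant automorphism of $L$, that is, by a scalar. Hence $\tilde G=G\times\C^*$. Similarly, the Lie derivative along an element of $\aut$ acts on sections over $M^{\reg}$, hence over $M$ by normality. It defines a derivation of $A$ that lies in the Lie algebra of $\tilde G$.
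\end{proof}

\subsection{Metrics and Hamiltonian potentials}
We identify a metric $\phi$ on $-(K_M+D)$ with the volume form $e^{-\phi}$ on $M^\circ$, and we write $\omega_\phi:=i\partial\bar\partial\phi$. Let $\cH$ be the set of $\xi$-invariant metrics that are smooth and strictly psh on $M^\circ$ and whose weights are locally bounded above on $M$.

Let $\phi\in\cH$. In holomorphic coordinates on $M^\circ$, the divergence of a $(1,0)$-vector field $V$ with respect to $e^{-\phi}$ is $\dv_\phi V=\partial_jV^j-V^j\partial_j\phi$. For a real holomorphic vector field $Y$, set $u_Y:=-\dv_\phi Y^{1,0}$. Then
\begin{equation}\label{ham}
\partial_{\bar k}u_Y=\phi_{j\bar k}(Y^{1,0})^j,\qquad u_{JY}=iu_Y,\qquad\frac{d}{ds}\exp(sY/2)^*\phi=(\Re u_Y)\circ\exp(sY/2).
\end{equation}
Thus $u_Y$ is real if and only if $JY$ preserves $\phi$. In that case $Y=\nabla u_Y$, so that $\exp(sY/2)^*\phi$ is convex in $s$. This applies in particular to $Y=X$.

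We call $\phi\in\cH$ \emph{proper} if its weights are locally bounded on $M$ and $u_X\to+\infty$ at infinity. Define
$$\psi_k:=\frac1m\log\sum_j|\sigma_j|^2+k\log(1+|z|^2)\quad(k\in\mathbb{N}_0),\qquad\psi:=\psi_0+|z|^2.$$
The function $u_X$ is bounded for $\psi_k$ and equals $\sum_ja_j|z_j|^2+O(1)$ for $\psi$. Hence $\psi$ is proper.

If $(\omega,\,f)$ is as in Theorem \ref{volthm} and $e^{-\phi}=e^{-f}\omega^n$, then \eqref{krs} and \eqref{normal} say that $\omega=\omega_\phi$ and $f=u_X$. Moreover $\phi\in\cH$. Indeed, when $D=0$ the upper bound on the weights is automatic, since psh functions on the regular part of a normal space extend across the singular set. The soliton is a shrinker precisely when $\phi$ is proper.

\subsection{The weighted volume functional}\label{wvol}
Let $\bar M$ be a resolution of the closure of $M$ in $\mathbb{P}^p\times\mathbb{P}^q$ that contains $M^\circ$ as the complement of a simple normal crossing divisor. For $k\geq1$, the form $\omega_{\psi_k}$ extends to a smooth semi-positive form $\theta_k$ on $\bar M$ of positive volume.

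We say that a psh metric $\varphi\not\equiv-\infty$ on $M^\circ$ has \emph{logarithmic growth} if $\varphi\leq\psi_k+C$ for some $k$. Then $\varphi-\psi_k$ extends to a $\theta_k$-psh function on $\bar M$, and we denote its non-pluripolar Monge-Amp\`ere measure \cite{BEGZ} by $\MA(\varphi)$. We write $\varphi\simeq\varphi'$ if $\varphi'-C\leq\varphi\leq\varphi'+C$ for some $C$. The following facts are known.

\begin{theorem}\label{pluri}
Let $\varphi$ and $\varphi'$ be psh metrics of logarithmic growth with $\varphi\leq\varphi'+C$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{(Monotonicity \cite{WN}).} $\int\MA(\varphi)\leq\int\MA(\varphi')$.
\item \textnormal{(Envelopes \cite[Lemma 3.7]{DDL1}).} If $\varphi\simeq\varphi'$ and $P$ is the largest psh metric below $\min(\varphi,\,\varphi')$, then
$\MA(P)\leq\mathbf{1}_{\{P=\varphi\}}\MA(\varphi)+\mathbf{1}_{\{P=\varphi'\}}\MA(\varphi')$.
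\item \textnormal{(Relative uniform estimate \cite{DDL1,DDL2}).} If $\int\MA(\varphi)=\int\MA(\varphi')>0$ and $\MA(\varphi)$ has $L^r$ density on $\bar M$ for some $r>1$, then $\varphi\simeq\varphi'$.
\end{enumerate}
\end{theorem}

Let us explain how to read off (iii). The model potential $P[\varphi']$ dominates $\varphi'$ up to a constant and has the same mass \cite{DDL1}, so $\varphi$ lies in its relative full mass class. In this class, the Monge-Amp\`ere equation with $L^r$ right-hand side has a solution that is unique up to a constant, and this solution is $\simeq P[\varphi']$ \cite[Theorem A and Section 4]{DDL2}.

For $\phi\in\cH$ and $\lambda\in\R$, we define the \emph{truncation}
$$\phi^\lambda:=\inf_{s\geq0}\left(\Phi_{-s}^*\phi+\lambda s\right)\leq\phi.$$

\begin{lemma}\label{trunc}
Let $\phi,\,\phi'\in\cH$ with $\phi'$ proper, and let $u,\,u'$ be the corresponding functions $u_X$.
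\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\phi^\lambda=\phi$ on $\{u\leq\lambda\}$, $\phi^\lambda\leq\phi'^\lambda+C_\lambda$, and $\inf u\geq\inf u'>-\infty$.
\item If $\lambda>\inf u$, then $\phi^\lambda$ is psh of logarithmic growth, with $k=O(1+|\lambda|)$, and
$$\MA(\phi^\lambda)=\mathbf{1}_{\{u<\lambda\}}\,\omega_\phi^n.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\Phi_{-s}^*\phi+\lambda s$ is convex in $s$ with derivative $\lambda-u\circ\Phi_{-s}$, which gives the first assertion. Choose $R$ such that $u'>\lambda$ outside $M_R$. The infimum defining $\phi'^\lambda(x)$ may then be restricted to those $s$ for which $\Phi_{-s}(x)\in M_R$. Since $\phi\leq\phi'+C$ on $M_R$, the second assertion follows. If $\lambda<\inf u'$, then $\phi'^\lambda\equiv-\infty$, so $\phi^\lambda\equiv-\infty$ and $\{u\leq\lambda\}$ is empty. Hence $\inf u\geq\inf u'$. Comparison with $\psi$ shows that both infima are finite.

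(ii) Since $\phi$ is $\xi$-invariant, Kiselman's minimum principle \cite{Kis} shows that $\phi^\lambda$ is psh. The backward orbit of $x$ reaches $M_1$ at a time $s\leq C\log(1+|z(x)|^2)$, and at that time $\Phi_{-s}^*\psi\leq\psi_0+Cs+1$ at $x$. This gives the growth bound for $\psi^\lambda$, and hence by (i) for $\phi^\lambda$.

Let $\Omega:=\bigcup_{s\geq0}\Phi_s(\{u<\lambda\})$. The complement of this open set is pluripolar, because $\phi^{\lambda'}=-\infty$ there for $\inf u<\lambda'<\lambda$. In $\Omega$, the set $\{u=\lambda\}$ is a smooth hypersurface transverse to $X$. On $\Omega\cap\{u\geq\lambda\}$, the infimum is attained at the time $s(x)$ defined by $u(\Phi_{-s(x)}(x))=\lambda$, which is smooth in $x$. Hence $\phi^\lambda$ is smooth on this set and agrees with $\phi$ to first order along the hypersurface. So $\phi^\lambda$ is locally $C^{1,1}$ on $\Omega$. Finally, on $\Omega\cap\{u>\lambda\}$ we have $\Phi_s^*\phi^\lambda=\phi^\lambda+\lambda s$ for small $s$. By \eqref{ham}, the non-zero vector $X^{1,0}$ lies in the kernel of $i\partial\bar\partial\phi^\lambda$, and so $\MA(\phi^\lambda)$ vanishes there.
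\end{proof}

Set $\vol_\phi(\lambda):=\int_{\{u_X<\lambda\}}\omega_\phi^n$ and $\vol:=\vol_\psi$. Lemma \ref{trunc} and Theorem \ref{pluri}(i) give, for every $\phi\in\cH$,
\begin{equation}\label{volineq}
\vol_\phi(\lambda)\leq\vol(\lambda)\leq C(1+|\lambda|)^n,\qquad\textrm{with $\vol_\phi=\vol$ if $\phi$ is proper.}
\end{equation}

\begin{definition}[Weighted volume, cf.~\cite{TZ2,CDS,SZ}]
$\W(\xi):=\int_\R e^{-\lambda}\vol(\lambda)\,d\lambda$.
\end{definition}

This is finite and independent of our choices. By Fubini's theorem, every $\phi\in\cH$ satisfies
\begin{equation}\label{Wineq}
\int e^{-u_X}\omega_\phi^n=\int_\R e^{-\lambda}\vol_\phi(\lambda)\,d\lambda\leq\W(\xi)\qquad\textrm{and}\qquad\int e^{-u_X/2}\omega_\phi^n<\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{volthm}]
Let $e^{-\phi}=e^{-f}\omega^n$. By \eqref{volineq} and \eqref{Wineq}, it remains to show that equality forces $\phi$ to be proper. If equality holds, then $\vol_\phi=\vol$, as both functions are left-continuous.

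Choose $b\geq0$ with $f\geq-b$ and let $\lambda>\max(0,\,\inf f)$. For $j\leq s\leq j+1$, we have $\Phi_{-s}^*\phi\geq\Phi_{-j-1}^*\phi-b$. Therefore
$$e^{-\phi^\lambda}\leq e^{b}\sum_{j\geq0}e^{-\lambda j}\,\Phi_{-j-1}^*e^{-\phi},$$
and so $e^{-\phi^\lambda}$ has finite mass. Locally on $\bar M$, the density of $e^{-\psi_k}$ is comparable to a product of rational powers of the moduli of the boundary coordinates. The density of $e^{-\phi^\lambda}$ is thus comparable to $|h|^2e^{-v}$ with $h$ holomorphic and $v$ psh. By strong openness \cite{GZ2}, $|h|^2e^{-rv}$ is locally integrable for some $r>1$, so this density lies in $L^r$. Now
$$\MA(\phi^\lambda)=\mathbf{1}_{\{f<\lambda\}}e^{f}e^{-\phi}\leq e^\lambda e^{-\phi^\lambda},$$
and Theorem \ref{pluri}(iii) yields $\phi^\lambda\simeq\psi^\lambda$. As $\phi\geq\phi^\lambda$, and as $\psi^\lambda=\psi$ on any given compact set for $\lambda$ large, the weights of $\phi$ are locally bounded.

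Suppose that $f(x)\leq\lambda$. Then $\phi^{\lambda+1}(x)=\phi^\lambda(x)=\phi(x)$, so $\psi^{\lambda+1}(x)\leq\psi^\lambda(x)+C_\lambda$. Choose $R$ such that the function $u_X$ of $\psi$ exceeds $\lambda+1$ outside $M_R$, and let $s(x)$ be the time at which the backward orbit of $x$ enters $M_R$. The infimum defining $\psi^{\lambda+1}(x)$ may be taken over $s\geq s(x)$, so $\psi^{\lambda+1}(x)\geq\psi^\lambda(x)+s(x)$. Thus $s(x)\leq C_\lambda$, and $\{f\leq\lambda\}$ is relatively compact in $M$.
\end{proof}

\subsection{Properties of shrinkers}
From now on, we represent a shrinker by the proper metric $\phi\in\cH$ for which
$$\mu:=e^{-\phi}=\W(\xi)^{-1}e^{-f}\omega^n.$$
This is a probability measure. The isometries in $G$ preserve $f$ by \eqref{normal}, so they form the stabiliser $K$ of $\phi$. This group is closed. For $c>\inf f$, it preserves the norm $\sup_{\{f<c\}}|\sigma|e^{-lm\phi/2}$ on each $A_{l,a}$. Hence $K$ is compact. We denote its Lie algebra by $\mathfrak{k}$.

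We begin with weighted integrability. The decomposition along the flow is as in \cite[Proposition 2.4]{CD}, but Lemma \ref{trunc} replaces the bound on the scalar curvature.

\begin{prop}\label{L2}
If $\phi_0$ and $\phi_1$ are shrinkers on $(M,\,D,\,\xi)$, then $\phi_1-\phi_0\in L^2(\mu_0)\cap L^2(\mu_1)$.
\end{prop}

\begin{proof}
For a shrinker $\phi$, let $h_s:=\Phi_s^*\phi-\phi$, so that $\partial_sh_s=f\circ\Phi_s$ and $\Phi_s^*\mu=e^{-h_s}\mu$. By \eqref{Wineq},
$$\int\exp\left(\tfrac12f\circ\Phi_s-h_s\right)d\mu=\int e^{f/2}\,d\mu<\infty.$$
Hence $g_s:=(\frac12f\circ\Phi_s-h_s)_+$ is bounded in $L^2(\mu)$ uniformly in $s$. Since $\partial_sh_s\leq2h_s+2g_s$ and $f\geq-b$, we find for $s\geq0$ that
$$-bs\leq h_s\leq2\int_0^se^{2(s-s')}g_{s'}\,ds',\qquad\textrm{and so}\qquad\|h_s\|_{L^2(\mu)}\leq Ce^{2s}.$$

Let $h^i_s$ denote this function for $\phi_i$. Choose $R$ such that $f_0,\,f_1\geq5$ outside $M_R$, and set $S:=\Phi_1(M_R)\setminus M_R$. Then $M=M_R\cup\bigcup_{j\geq0}\Phi_j(S)$, and $h^i_j\geq5j$ on $S$. On the compact set $\Phi_1(M_R)\supseteq M_R$, the function $\phi_1-\phi_0$ is bounded and so $\mu_0$ and $\mu_1$ are comparable. Consequently,
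$$\int_{\Phi_j(S)}|\phi_1-\phi_0|^2\,d\mu_i=\int_S|\phi_1-\phi_0+h^1_j-h^0_j|^2e^{-h^i_j}\,d\mu_i\leq Ce^{4j}e^{-5j},$$
and we sum over $j$.
\end{proof}

Fix an affine Zariski open set $U\subseteq M^\circ$ with trivial canonical bundle. Suppose that a holomorphic function on $U$ is square-integrable against a volume form whose weights are locally bounded above on $M$. Since $D\geq0$, it is then locally square-integrable on $M^{\reg}$, and so it extends to $M$.

A \emph{subgeodesic} is a family $(\phi_t)_{0<t<1}$ of metrics such that $\phi_{\Re\tau}$ is psh on $M^\circ\times\{0<\Re\tau<1\}$. At each point of $M^\circ$, it is either convex in $t$ or identically $-\infty$. The next lemma is a version of Berndtsson's theorem \cite{Ber}, which we prove by the method of Guan-Zhou \cite{GZ1}.

\begin{lemma}\label{convex}
Let $\phi$ be a shrinker and let $\phi_t\geq\phi-C$ be a $\xi$-invariant subgeodesic whose weights are locally bounded above on $M$, uniformly in $t$. Then $\ell(t):=-\log\int e^{-\phi_t}$ is convex.
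\end{lemma}

\begin{proof}
The function $\ell$ is finite, and it is continuous by dominated convergence. Write $\phi_\tau$ and $\ell(\tau)$ for $\phi_{\Re\tau}$ and $\ell(\Re\tau)$, and let $\mathbb{D}$ be a disc in the strip with centre $\tau_0$. The optimal $L^2$ extension theorem \cite{Blo,GZ1} on the Stein manifold $U\times\mathbb{D}$ gives a holomorphic function $H$ with $H(\cdot,\,\tau_0)=1$ and
$$\frac{1}{|\mathbb{D}|}\int_{\mathbb{D}}\int_U|H|^2e^{-\phi_\tau}\leq\int_Ue^{-\phi_{\tau_0}}.$$
It extends to $M\times\mathbb{D}$. Averaging over the torus generated by $\xi$ preserves both properties and makes $H$ a function of $\tau$ alone. By Jensen's inequality, the mean of $\log|H|^2-\ell$ over $\mathbb{D}$ is then at most $-\ell(\tau_0)$. The mean of $\log|H|^2$ is non-negative, so $\ell$ is subharmonic.
\end{proof}

We next identify the extremals of the Poincar\'e inequality.

\begin{lemma}\label{poincare}
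Let $\phi$ be a shrinker and let $w\in L^2(\mu)$ be real-valued and $\xi$-invariant. Suppose that the distributional derivative $\bar\partial w$ on $M^\circ$ lies in $L^2(\mu)$ and that
$$\int w\,d\mu=0,\qquad\int|\bar\partial w|^2_\omega\,d\mu\leq\int w^2\,d\mu.$$
Then $w=u_Y$ almost everywhere for some $Y\in\aut$.
\end{lemma}

\begin{proof}
Let $\phi'\in\cH$ with $\phi'\simeq\phi$. We first note that every $\xi$-invariant $h\in L^2(\mu)$ with $\bar\partial h\in L^2$ satisfies
\begin{equation}\label{Q}
Q_{\phi'}(h):=\int|\bar\partial h|^2_{\omega_{\phi'}}e^{-\phi'}-\inf_{c\in\C}\int|h-c|^2e^{-\phi'}\geq0.
\end{equation}
Indeed, apply H\"ormander's estimate \cite[Chapter VIII, Theorem 6.1]{Dem} on $U$ to $\bar\partial h$, viewed as a $-K_U$-valued $(n,1)$-form. This requires no completeness of $\omega_{\phi'}$. It shows that the first integral bounds the squared distance from $h$ to the space of square-integrable holomorphic functions on $U$, all of which extend to $M$. The orthogonal projection of $h$ onto this space is $\xi$-invariant, hence constant. This proves \eqref{Q}.

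By hypothesis, $Q_\phi(w)=0$. Vary $w$ by $\xi$-invariant complex-valued functions in $C^\infty_c(M^\circ)$. With $V:=\nabla^{1,0}w$, this gives $\dv_\phi V=-w$ in the weak sense, and so $w$ is smooth on $M^\circ$.

We now vary the metric. If $\chi\in C_c^\infty(M^\circ)$ is real and $\xi$-invariant, then $\phi+\epsilon\chi\in\cH$ for small $\epsilon$ of either sign. By \eqref{Q},
\begin{equation}\label{firstvar}
0=\frac{d}{d\epsilon}\Big|_{\epsilon=0}Q_{\phi+\epsilon\chi}(w)=\int\left(-\chi_{j\bar k}V^j\overline{V^k}-\chi|V|^2+\chi w^2\right)d\mu,
\end{equation}
where $|V|^2=\phi_{j\bar k}V^j\overline{V^k}$. Set $\delta_j:=\partial_j-\partial_j\phi$. Then $\delta_jV^j=-w$ and $\delta_{\bar k}\partial_j=\partial_j\delta_{\bar k}+\phi_{j\bar k}$, so that
\begin{equation*}
\begin{split}
\delta_{\bar k}\delta_j\big(V^j\overline{V^k}\big)&=\delta_{\bar k}\big(-w\overline{V^k}+V^j\partial_j\overline{V^k}\big)\\
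&=\big(w^2-|V|^2\big)+\partial_{\bar k}V^j\,\partial_j\overline{V^k}+\big(-V^j\partial_jw+|V|^2\big)=w^2-|V|^2+|\bar\partial V|^2.
\end{split}
\end{equation*}
The last step uses the symmetry of $\nabla_{\bar j}\nabla_{\bar k}w$. Integrating by parts in \eqref{firstvar}, we obtain $\int\chi|\bar\partial V|^2\,d\mu=0$. Thus $V$ is holomorphic on $M^\circ$.

It remains to extend $V$ across $D$. As $f\to\infty$, we see from \eqref{ham} that $\phi-\psi_1\to\infty$ at infinity. A regularised maximum $\psi'$ of $\phi$ and $\psi_1+c$ therefore lies in $\cH$ and satisfies $\psi'\simeq\phi$. For $c$ large, it equals $\psi_1+c$ on any given compact subset of $M$. Let $\phi':=(1-\epsilon)\phi+\epsilon\psi'$ and
$$E_\epsilon:=(1-\epsilon)^{-1}|\bar\partial w|^2_\omega-|\bar\partial w|^2_{\omega_{\phi'}}\geq0.$$
Then $E_\epsilon/\epsilon\to|V|^2_{\omega_{\psi'}}$ pointwise as $\epsilon\downarrow0$. Since $|\phi'-\phi|\leq C\epsilon$ and $Q_{\phi'}(w)\geq0=Q_\phi(w)$, we also have $\int E_\epsilon\,d\mu\leq C\epsilon$. By Fatou's lemma, $V$ is locally square-integrable on $M^{\reg}$ with respect to a smooth metric, so it extends holomorphically to $M^{\reg}$.

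Near a general point of a component $\{y_1=0\}$ of $D$ with coefficient $d>0$, write $\phi=\phi_\sigma+d\log|y_1|^2$ with $\phi_\sigma$ bounded and psh. Then
$$w=V^j\partial_j\phi_\sigma+d\,\frac{V^1}{y_1}-\partial_jV^j.$$
Both $w$ and the gradient of a bounded psh function are locally square-integrable. Hence so is $V^1/y_1$, which means that $V$ is tangent to $D$. We take $Y:=2\Re V$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The initial velocity of the geodesic joining two shrinkers}
The following proposition is the main step in the proof.

\begin{prop}\label{key}
Let $\phi_0$ and $\phi_1$ be shrinkers on $(M,\,D,\,\xi)$. Then there exist a subgeodesic $\phi_t$ and a vector field $Y\in\aut$ with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The function $u_Y$, defined with respect to $\phi_0$, is real and lies in $L^2(\mu_0)$, and $\int u_Y\,d\mu_0=0$.
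\item $\phi_0+tu_Y\leq\phi_t\leq(1-t)\phi_0+t\phi_1$ for all $0<t<1$.
\item Every element of $G$ that preserves $\phi_0$ and $\phi_1$ preserves $\phi_t$ and $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\kappa\in\R$ and $P\leq\min(\phi_0,\,\phi_1-\kappa)$ is psh, then $P+t\kappa$ is a subgeodesic lying below $(1-t)\phi_0+t\phi_1$. Such $P$ exist by Lemma \ref{trunc}. Let $\phi_t$ be the upper envelope of all subgeodesics below $(1-t)\phi_0+t\phi_1$. This bound is continuous, so $\phi_t$ coincides with its upper semi-continuous regularisation and is itself a subgeodesic. It has the invariance in (iii). By convexity in $t$, we may define
$$w:=\lim_{t\downarrow0}\frac{\phi_t-\phi_0}{t},\qquad w':=\lim_{t\uparrow1}\frac{\phi_1-\phi_t}{1-t},$$
and we have
\begin{equation}\label{sandwich}
w\leq\frac{\phi_t-\phi_0}{t}\leq\phi_1-\phi_0\leq\frac{\phi_1-\phi_t}{1-t}\leq w'.
\end{equation}
We will show that Lemma \ref{poincare} applies to $w$. The first step uses the relationship between velocities and contact sets of envelopes, which is due to Darvas \cite{Dar} in the compact case.

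\begin{claim}\label{c1}
$w\in L^2(\mu_0)$, $w'\in L^2(\mu_1)$, and $\int w\,d\mu_0\geq\int w'\,d\mu_1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c1}]
By Lemma \ref{trunc}, $\inf f_0=\inf f_1$, and $\phi_0^\lambda\simeq\phi_1^\lambda$ for every larger $\lambda$. Let $P$ be the largest psh metric below $\min(\phi_0^\lambda,\,\phi_1^\lambda-\kappa)$. Then $P\simeq\phi_0^\lambda$, so $\MA(P)$ has mass $\vol(\lambda)$. Moreover, $\phi_t\geq P+t\kappa$.

At a point where $f_0<\lambda$ and $P=\phi_0^\lambda$, we have $P=\phi_0$, and hence $w\geq\kappa$. Likewise, $w'\leq\kappa$ at a point where $f_1<\lambda$ and $P=\phi_1^\lambda-\kappa$. Theorem \ref{pluri}(ii) and Lemma \ref{trunc}(ii) therefore give
$$\vol(\lambda)\leq\int_{\{f_0<\lambda,\;w\geq\kappa\}}\omega_0^n+\int_{\{f_1<\lambda,\;w'\leq\kappa\}}\omega_1^n.$$
Multiply by $e^{-\lambda}$, integrate in $\lambda$, and divide by $\W(\xi)$. The result is
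\begin{equation}\label{law}
\mu_0(w\geq\kappa)+\mu_1(w'\leq\kappa)\geq1\qquad\textrm{for all $\kappa\in\R$.}
\end{equation}
Together with \eqref{sandwich}, this shows that
$$\mu_0(w<\kappa)\leq\mu_1(\phi_1-\phi_0\leq\kappa)\qquad\textrm{and}\qquad\mu_1(w'>\kappa)\leq\mu_0(\phi_1-\phi_0\geq\kappa).$$
The integrability now follows from \eqref{sandwich} and Proposition \ref{L2}. The inequality between the means follows from \eqref{law} by integration in $\kappa$.
\end{proof}

We do not know that $w$ is exponentially integrable, so we truncate $\phi_t$ in the next step.

\begin{claim}\label{c2}
$\int w\,d\mu_0=0$ and $\displaystyle\limsup_{t\downarrow0}\frac{2}{t^2}\int(\phi_t-\phi_0-tw)\,d\mu_0\leq\int w^2\,d\mu_0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c2}]
For $N>0$, define
$$\ell_N(t):=-\log\int e^{-\max(\phi_t,\,\phi_0-Nt)},\qquad0\leq t\leq1.$$
This is convex on $(0,\,1)$ by Lemma \ref{convex}. It is continuous on $[0,\,1]$ by dominated convergence, since $w'<\infty$ almost everywhere. We have $\ell_N(0)=0$, and Proposition \ref{L2} gives
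$$\ell_N(1)\leq-\log\big(1-\mu_1(\phi_0-\phi_1>N)\big)=O(N^{-2})\qquad\textrm{as $N\to\infty$.}$$
By dominated convergence again,
$$\int w\,d\mu_0\leq\int\max(w,\,-N)\,d\mu_0=\ell_N'(0)\leq\ell_N(1).$$
Thus $\int w\,d\mu_0\leq0$. Exchanging $\phi_0$ and $\phi_1$ replaces $w$ by $-w'$, so $\int w'\,d\mu_1\geq0$. By Claim \ref{c1}, both integrals vanish.

Now take $N=1/t$ and set $h_t:=\max(\phi_t-\phi_0,\,-1)$. Then
$$1-\int e^{-h_t}\,d\mu_0\leq\ell_N(t)\leq t\,\ell_N(1)=O(t^3),$$
and hence
$$\int(\phi_t-\phi_0-tw)\,d\mu_0\leq\int h_t\,d\mu_0\leq\int\big(e^{-h_t}-1+h_t\big)\,d\mu_0+O(t^3).$$
We have $0\leq e^{-h}-1+h\leq h^2$ for $h\geq-1$. Furthermore, $h_t/t\to w$ almost everywhere, and $|h_t|/t\leq|w|+|\phi_1-\phi_0|\in L^2(\mu_0)$. The claim follows by dominated convergence.
\end{proof}

\begin{claim}\label{c3}
$\partial w\in L^2(\mu_0)$ and $\int|\partial w|^2_{\omega_0}\,d\mu_0\leq\int w^2\,d\mu_0$.
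\end{claim}

\begin{proof}[Proof of Claim \ref{c3}]
Let $V$ be a smooth $(1,0)$-vector field with compact support in $M^\circ$. Choose $\chi\in C_c^\infty(M^\circ)$ with $0\leq\chi\leq1$ and $\chi=1$ near the support of $V$, and set $v_t:=\phi_t-\phi_0$. Evaluating the Levi form of $\phi_{\Re\tau}$ on $2\partial_\tau+V$, we see that
$$\chi\,\ddot v_t+2\Re(V\cdot\dot v_t)+(\phi_t)_{j\bar k}V^j\overline{V^k}\geq0$$
as distributions on $M^\circ\times(0,\,1)$. Integration against $\mu_0$ gives $\alpha''\geq2\beta'-\gamma$ as distributions on $(0,\,1)$, where
$$\alpha(t):=\int\chi v_t\,d\mu_0,\qquad\beta(t):=\Re\int v_t\dv_{\phi_0}V\,d\mu_0,\qquad\gamma(t):=\int(\phi_t)_{j\bar k}V^j\overline{V^k}\,d\mu_0.$$
In $\gamma$, the derivatives of $v_t$ are understood to fall on the test function. By \eqref{sandwich} and Claim \ref{c1}, $v_t/t\to w$ in $L^2(\mu_0)$. So the three functions are continuous on $[0,\,1)$, $\alpha$ is convex, $\alpha(0)=\beta(0)=0$, and
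$$\alpha'(0)=\int\chi w\,d\mu_0,\qquad\beta'(0)=\Re\int w\dv_{\phi_0}V\,d\mu_0,\qquad\gamma(0)=\int|V|^2\,d\mu_0.$$
We integrate twice and use the inequality $v_t-tw\geq0$ to obtain
$$\int(v_t-tw)\,d\mu_0\geq\alpha(t)-t\alpha'(0)\geq\frac{t^2}{2}\big(2\beta'(0)-\gamma(0)\big)+o(t^2).$$
By Claim \ref{c2}, it follows that
$$2\Re\int w\dv_{\phi_0}V\,d\mu_0-\int|V|^2\,d\mu_0\leq\int w^2\,d\mu_0.$$
Since $V$ is arbitrary, the Riesz representation theorem gives the claim.
\end{proof}

As $w$ is real, $|\partial w|=|\bar\partial w|$. Lemma \ref{poincare} now shows that $w=u_Y$ almost everywhere for some $Y\in\aut$. This proves (i), and (iii) holds because $Y=\nabla u_Y$. The first inequality in (ii) holds almost everywhere by \eqref{sandwich}. It then holds everywhere, because $\phi_t$ is psh and $\phi_0+tu_Y$ is continuous.
\end{proof}

\subsection{A Matsushima-type theorem}
Let $\phi$ be a shrinker with isometry group $K\subseteq G$.

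\begin{theorem}[{cf.~\cite[Theorem 3.1]{CD}, \cite[Theorem 1.1]{EZ}}]\label{mats}
$\aut=\mathfrak{k}\oplus J\mathfrak{k}$.
\end{theorem}

\begin{proof}
Let $\mathcal{K}$ be the real vector space of those functions $u_Z$, $Z\in\aut$, that are real, lie in $L^2(\mu)$, and have mean zero. It is finite-dimensional by Lemma \ref{group}. Note that a non-positive element of $\mathcal{K}$ vanishes.

Let $Y\in\aut$ and $s>0$. Then $\exp(sY/2)^*\phi$ is a shrinker, so Proposition \ref{key} provides $w_s\in\mathcal{K}$ with
$$w_s\leq\frac{\exp(sY/2)^*\phi-\phi}{s}.$$
As $s\downarrow0$, the right-hand side converges pointwise to $\Re u_Y$. The functions $w_s$ stay bounded in $\mathcal{K}$, for otherwise a subsequence of $w_s/\|w_s\|$ would converge to a non-zero non-positive element. A subsequential limit $w_+\in\mathcal{K}$ therefore exists, and it satisfies $w_+\leq\Re u_Y$. The same argument for $-Y$ gives $w_-\in\mathcal{K}$ with $w_-\leq-\Re u_Y$. Then $w_++w_-\leq0$, so $w_++w_-=0$ and $\Re u_Y=w_+\in\mathcal{K}$.

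Applying this to $JY$ shows that $\Im u_Y\in\mathcal{K}$ as well. By \eqref{ham}, $Y=Z_1+JZ_2$ with $u_{Z_1}$ and $u_{Z_2}$ real, that is, with $JZ_1,\,JZ_2\in\mathfrak{k}$. The sum is direct because $u_Y$ is both real and imaginary for $Y\in\mathfrak{k}\cap J\mathfrak{k}$.
\end{proof}

Let $T$ be a maximal torus of $K$. Its Lie algebra $\mathfrak{t}$ contains the central element $\xi$ of $\mathfrak{k}$, and it is its own centraliser in $\mathfrak{k}$. Theorem \ref{mats} therefore implies the following.

\begin{corollary}\label{maxtorus}
Every element of $\aut$ that commutes with $T$ lies in $\mathfrak{t}\oplus J\mathfrak{t}$. In particular, $T$ is a maximal compact torus of $G_0$.
\end{corollary}

We can now treat the case of a fixed soliton vector field.

\begin{prop}\label{fixed}
Any two shrinkers $\phi_0,\,\phi_1$ on $(M,\,D,\,\xi)$ differ by an element of $G_0$.
\end{prop}

\begin{proof}
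By Iwasawa's theorem, the maximal compact tori of $G_0$ are conjugate. By Corollary \ref{maxtorus}, we may thus assume that a single torus $T$ is a maximal torus in the isometry groups of both shrinkers. Let $\phi_t$ and $Y$ be as in Proposition \ref{key}. Then $JY$ preserves $\phi_0$ and commutes with $T$. Hence $JY\in\mathfrak{t}$, and so $JY$ preserves every $\phi_t$.

Set $F_t:=\exp(-tY/2)\in G_0$. The flow of $Y^{1,0}$ is holomorphic in complex time, so $F_t^*\phi_t$ is again a subgeodesic. By Proposition \ref{key}(ii) and \eqref{ham}, at each point of $M^\circ$ we have
$$\phi_0+O(t^2)=F_t^*(\phi_0+tu_Y)\leq F_t^*\phi_t\leq F_t^*\big((1-t)\phi_0+t\phi_1\big).$$
The convex function $t\mapsto F_t^*\phi_t$ therefore starts at $\phi_0$ with non-negative slope, and so $F_t^*\phi_t\geq\phi_0$. Letting $t\uparrow1$ gives $F_1^*\phi_1\geq\phi_0$. Both metrics define probability measures, so they are equal.
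\end{proof}

\begin{proof}[Proof of Corollary \ref{reductive}]
Proposition \ref{fixed}, applied to $\phi$ and $g^*\phi$ for $g\in G$, shows that the compact group $K$ meets every component of $G$. The result now follows from Theorem \ref{mats}.
\end{proof}

\subsection{A volume minimising principle}
The next proof adapts that of \cite[Lemma 3.5]{CD}.

\begin{lemma}\label{minimise}
Let $\phi$ be a shrinker on $(M,\,D,\,\xi)$, let $T$ be a maximal torus of $K$, and let $\zeta\in\mathfrak{t}$ be such that $(M,\,D,\,\zeta)$ is a polarised log Fano fibration for the same algebraic structure. Then $\W(\zeta)\geq\W(\xi)$, with equality only if $\zeta=\xi$.
\end{lemma}

\begin{proof}
For $Y\in J\mathfrak{t}$ and $s\in\R$, convexity gives $\exp(sY/2)^*\phi\geq\phi+su_Y$. Consequently,
\begin{equation}\label{mgf}
\int e^{-su_Y}\,d\mu\geq1.
\end{equation}
For $Y=X$, the left-hand side is finite for $|s|\leq\frac12$ by \eqref{Wineq}. Differentiating at $s=0$ gives $\int f\,d\mu=0$.

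Now let $u:=u_{-J\zeta}$. Since $\phi$ is $\zeta$-invariant, Lemma \ref{trunc} and \eqref{Wineq} apply with $\zeta$ in place of $\xi$. In particular, $u$ is bounded below. As $s\downarrow0$, the functions $(1-e^{-su})/s$ increase to $u$, so \eqref{mgf} shows that $u\in L^1(\mu)$ and $\int u\,d\mu\leq0$. By Jensen's inequality,
$$\W(\zeta)\geq\int e^{-u}\omega^n=\W(\xi)\int e^{f-u}\,d\mu\geq\W(\xi).$$
Equality forces $f-u$ to be constant, and hence $\zeta=\xi$.
\end{proof}

\subsection{Conjugacy of maximal tori}
The following is a version for pairs of a theorem of Esparza \cite[Proposition 5.17]{Esp}. We include a proof, which uses his idea of restricting the tori to infinitesimal neighbourhoods of the central fibre.

\begin{prop}\label{tori}
In the setting of Theorem \ref{main}, let $T_i$ be a maximal torus of the isometry group $K_i$ of $\omega_i$. Then there is a biholomorphism $F$ of $(M,\,D)$ that carries the first algebraic structure to the second and satisfies $FT_0F^{-1}=T_1$.
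\end{prop}

\begin{proof}
For both structures, $\pi:M\to B$ is the Remmert reduction of $M$. So we may regard $B$ as a single complex space with two vertices $o_0$ and $o_1$. Let $\Gamma$ be the group generated by the complexified tori $T_0^\C$ and $T_1^\C$. It acts on $B$.

\begin{claim}\label{vertex}
$o_0$ and $o_1$ lie in the same $\Gamma$-orbit.
\end{claim}

\begin{proof}[Proof of Claim \ref{vertex}]
Consider the $\Gamma$-conjugates of the holomorphic vector fields on $B$ that generate $T_0^\C$ and $T_1^\C$. Their complex flows lie in $\Gamma$. Let $d(y)$ be the dimension of their span in the Zariski tangent space at $y$. This function is $\Gamma$-invariant, and by symmetry we may assume that $d(o_0)\leq d(o_1)=:d$.

Choose $d$ of these vector fields $v_1,\ldots,v_d$ that are independent at $o_1$. Choose $\xi_1$-eigenfunctions $z_1,\ldots,z_d$ vanishing at $o_1$ such that the matrix $(v_i\cdot z_j)$ is invertible at $o_1$. The flow of $-X_1$ moves $o_0$ arbitrarily close to $o_1$. By the implicit function theorem, the flows of the $v_i$ then move it to a point $y$ near $o_1$ at which $z_1=\dots=z_d=0$. At $y$, the matrix $(v_i\cdot z_j)$ is invertible, whereas $X_1\cdot z_j=0$ for all $j$. If $y\neq o_1$, then $X_1(y)\neq0$, so $d(o_0)=d(y)\geq d+1$. This is a contradiction, and therefore $y=o_1$.
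\end{proof}

After transporting the second structure by an element of $\Gamma$, we may assume that $o_0=o_1=o$. The group generated by the two tori, which we still call $\Gamma$, now fixes $o$. Use the same $L$ for both structures, and let $A^0$ and $A^1$ be the two section rings. By Section \ref{alg}, they have the same completion $\hat A=\bigoplus_l\hat A_l$, and $A^i$ is the span of the $T_i$-eigenvectors in $\hat A$. Each component of $D$ defines a closed $\Gamma$-invariant ideal in $\hat A$, whose intersection with $A^i$ is the ideal of that component.

Let $\Gamma_k$ be the image of $\Gamma$ in the general linear group of the finite-dimensional space $\bigoplus_{l\leq k}\hat A_l/\mathfrak{m}^k\hat A_l$. Being generated by two algebraic tori, $\Gamma_k$ is a connected linear algebraic group \cite[Proposition 2.2]{Bor}. Its maximal tori are conjugate, so the Zariski closed set
$$C_k:=\{\gamma\in\Gamma_k\,|\,\textrm{$\gamma T_1\gamma^{-1}$ commutes with $T_0$ in $\Gamma_k$}\}$$
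is non-empty. The $C_k$ form an inverse system under morphisms.

By Baire's theorem, a decreasing sequence of non-empty constructible subsets of a complex variety has non-empty intersection. Hence the set $C_k':=\bigcap_{j\geq k}\operatorname{im}(C_j\to C_k)$ is non-empty. The same fact, applied to fibres, shows that $C'_{k+1}\to C'_k$ is surjective. Thus $\varprojlim C_k$ has an element $\gamma$. This is a graded automorphism of $\hat A$ that preserves the ideals of the components of $D$, and $\gamma T_1\gamma^{-1}$ commutes with $T_0$.

It follows that $\gamma T_1\gamma^{-1}$ acts continuously on each eigenspace $A^0_{l,a}$. It is therefore a compact connected subgroup of the group $\tilde G=G\times\C^*$ of Lemma \ref{group} for the first structure, and it centralises $T_0$. By Corollary \ref{maxtorus}, it lies in $T_0\times S^1$. Every $T_0$-eigenvector in $\hat A_l$ is thus an eigenvector of $\gamma T_1\gamma^{-1}$, which means that $A^0\subseteq\gamma(A^1)$. The same argument for $\gamma^{-1}$ gives the reverse inclusion. Hence $\gamma$ induces an isomorphism $F:\Proj A^0\to\Proj A^1$ that preserves $D$ and satisfies both $F^{-1}T_1F\subseteq T_0$ and $FT_0F^{-1}\subseteq T_1$.
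\end{proof}

\subsection{Proof of Theorem \ref{main}}
Pull back $\omega_1$ and $\xi_1$ by the biholomorphism of Proposition \ref{tori}. We may then assume that the two algebraic structures agree and that a single torus $T$ is a maximal torus of both isometry groups. Its Lie algebra contains $\xi_0$ and $\xi_1$. Applying Lemma \ref{minimise} to each shrinker, we find that
$$\W(\xi_0)\leq\W(\xi_1)\leq\W(\xi_0),$$
and hence that $\xi_0=\xi_1$. Proposition \ref{fixed} now provides the required biholomorphism.

If $\xi_0=\xi_1$ from the outset, then the two algebraic structures already agree by Section \ref{alg}, and Proposition \ref{fixed} applies directly. This gives the last assertion of the theorem.\qed

\begin{thebibliography}{BBEGZ19}

\bibitem[BBEGZ19]{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj, and A.~Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).

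\bibitem[BWN14]{BWN} R.~Berman and D.~Witt Nystr\"om, \emph{Complex optimal transport and the pluripotential theory of K\"ahler-Ricci solitons}, arXiv:1401.8264.

\bibitem[Ber15]{Ber} B.~Berndtsson, \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. \textbf{200} (2015).

\bibitem[B{\l}o13]{Blo} Z.~B{\l}ocki, \emph{Suita conjecture and the Ohsawa-Takegoshi extension theorem}, Invent. Math. \textbf{193} (2013).

\bibitem[BL00]{BL} S.~Bobkov and M.~Ledoux, \emph{From Brunn-Minkowski to Brascamp-Lieb and to logarithmic Sobolev inequalities}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[Bor91]{Bor} A.~Borel, \emph{Linear algebraic groups}, second edition, Springer, 1991.

\bibitem[BEGZ10]{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj, and A.~Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205} (2010).

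\bibitem[CZ10]{CZ} H.-D.~Cao and D.~Zhou, \emph{On complete gradient shrinking Ricci solitons}, J. Differential Geom. \textbf{85} (2010).

\bibitem[Cif22]{Cif} C.~Cifarelli, \emph{Uniqueness of shrinking gradient K\"ahler-Ricci solitons on non-compact toric manifolds}, J. Lond. Math. Soc. \textbf{106} (2022).

\bibitem[CD26a]{CD0} R.~J.~Conlon and A.~Deruelle, \emph{Uniqueness of shrinking K\"ahler-Ricci solitons on resolutions of K\"ahler cones}, arXiv:2607.26054.

\bibitem[CD26b]{CD} R.~J.~Conlon and A.~Deruelle, \emph{Uniqueness of the soliton vector field of a shrinking gradient K\"ahler-Ricci soliton}, arXiv:2610.02164.

\bibitem[CDS24]{CDS} R.~J.~Conlon, A.~Deruelle, and S.~Sun, \emph{Classification results for expanding and shrinking gradient K\"ahler-Ricci solitons}, Geom. Topol. \textbf{28} (2024).

\bibitem[Dar17]{Dar} T.~Darvas, \emph{The Mabuchi completion of the space of K\"ahler potentials}, Amer. J. Math. \textbf{139} (2017).

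\bibitem[DDL18]{DDL1} T.~Darvas, E.~Di Nezza, and C.~H.~Lu, \emph{Monotonicity of nonpluripolar products and complex Monge-Amp\`ere equations with prescribed singularity}, Anal. PDE \textbf{11} (2018).

\bibitem[DDL21]{DDL2} T.~Darvas, E.~Di Nezza, and C.~H.~Lu, \emph{Log-concavity of volume and complex Monge-Amp\`ere equations with prescribed singularity}, Math. Ann. \textbf{379} (2021).

\bibitem[Dem12]{Dem} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[Esp25]{Esp} C.~Esparza, \emph{Uniqueness of asymptotically conical shrinking gradient K\"ahler-Ricci solitons}, arXiv:2502.13521.

\bibitem[EZ26]{EZ} C.~Esparza and J.~Zhang, \emph{A Matsushima theorem, uniqueness, and K-polystability for K\"ahler-Ricci shrinkers}, arXiv:2610.03592.

\bibitem[FIK03]{FIK} M.~Feldman, T.~Ilmanen, and D.~Knopf, \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons}, J. Differential Geom. \textbf{65} (2003).

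\bibitem[GZ15a]{GZ1} Q.~Guan and X.~Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. \textbf{181} (2015).

\bibitem[GZ15b]{GZ2} Q.~Guan and X.~Zhou, \emph{A proof of Demailly's strong openness conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem[HZ26]{HZ} M.~Hallgren and J.~Zhang, \emph{Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations}, arXiv:2605.25213.

\bibitem[Kis78]{Kis} C.~O.~Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. \textbf{49} (1978).

\bibitem[Koi90]{Koi} N.~Koiso, \emph{On rotationally symmetric Hamilton's equation for K\"ahler-Einstein metrics}, Adv. Stud. Pure Math. \textbf{18-I} (1990).

\bibitem[LZ26]{LZ} Y.~Li and J.~Zhang, \emph{Gromov-Hausdorff limits of noncollapsed K\"ahler-Ricci flows and the geometry of Ricci shrinkers}, arXiv:2607.25644.

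\bibitem[RWN14]{RWN} J.~Ross and D.~Witt Nystr\"om, \emph{Analytic test configurations and geodesic rays}, J. Symplectic Geom. \textbf{12} (2014).

\bibitem[SZ24]{SZ} S.~Sun and J.~Zhang, \emph{K\"ahler-Ricci shrinkers and Fano fibrations}, arXiv:2410.09661.

\bibitem[TZ00]{TZ1} G.~Tian and X.~Zhu, \emph{Uniqueness of K\"ahler-Ricci solitons}, Acta Math. \textbf{184} (2000).

\bibitem[TZ02]{TZ2} G.~Tian and X.~Zhu, \emph{A new holomorphic invariant and uniqueness of K\"ahler-Ricci solitons}, Comment. Math. Helv. \textbf{77} (2002).

\bibitem[WN19]{WN} D.~Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge-Amp\`ere masses}, Indiana Univ. Math. J. \textbf{68} (2019).

\bibitem[XZ26]{XZ} T.~Xu and Z.~Zhang, \emph{On the structure of K\"ahler-Ricci shrinkers}, arXiv:2610.28238.

\end{thebibliography}

\end{document}
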